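\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{subsubsection}{section}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{externalthm}{Theorem}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{fact}[subsubsection]{Fact}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\unit}{\mathsf{1}}
\newcommand{\DOp}{\mathsf{D}}
\newcommand{\POp}{\mathsf{P}}
\newcommand{\Hand}{\mathsf{Hand}}
\newcommand{\Blk}{\mathsf{Blk}}
\newcommand{\Dom}{\mathsf{Dom}}
\newcommand{\diag}{\mathrm{diag}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Coalg}{Coalg}
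\DeclareMathOperator{\Hopf}{Hopf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Framed handles and the prop of homotopy Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the prop which governs Hopf algebras with an $E_m$ product and an $E_n$ coproduct,
for all $m,n\geq 1$ such that $m+n\geq 3$.
Its operations are framed partial diffeomorphisms between disjoint unions of copies of the handle $\RR^n\times\RR^m$.
The result holds in every symmetric monoidal $\infty$-category,
with unit and counit, and without any connectivity or finiteness assumption.

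We deduce that the orthogonal group $O(m+n)$ acts on the $\infty$-category of these Hopf algebras,
mixing the product with the coproduct,
and that framed diffeomorphism groups of $(m+n)$-dimensional handlebodies act on their tensor powers.
\end{abstract}

\maketitle

\part*{Foreword}

Props go back to the work of Adams and Mac Lane on the higher homotopies of a product and a coproduct~\cite{MacLane}.
For a product alone, these homotopies were understood by Boardman--Vogt~\cite{BV} and May~\cite{May}:
they are parametrized by little $m$-cubes.
Much of the usefulness of $E_m$-algebras comes from this geometric answer.
It identifies the operations with configuration spaces,
it shows that $O(m)$ acts on the category of $E_m$-algebras,
and it attaches invariants to framed manifolds.
In spaces, the passage to objects with inverses has an equally geometric description:

\begin{externalthm}[G. Segal~\cite{Segal}, see also P. May~\cite{May}]
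The group completion of the free $E_m$-algebra on a space $X$ is $\Omega^m\Sigma^m X_+$.
\end{externalthm}

For structures with several outputs, Fresse~\cite{Fresse} constructed model structures on categories of props
and proved that algebras over a cofibrant prop are homotopy invariant.
This theory has been continued by Yalin~\cite{Yalin}, by Hoffbeck--Leray--Vallette~\cite{HLV},
and, for coalgebras, by Petersen--Roca i Lucio--Yalin~\cite{PRY}.
These results take the prop as given.
They leave the question of what the prop is in the motivating example,
a Hopf algebra whose product and coproduct both carry higher commutativity homotopies.
Fresse also points out that Hopf algebras with unit and counit
lie outside the homotopy theory of dg-props in positive characteristic~\cite[\S\S 4.8--4.10]{Fresse}.

It is easy to define an $(E_m,E_n)$-Hopf algebra in the language of $\infty$-categories:
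it is an $E_m$-algebra in $E_n$-coalgebras which has an antipode.
This definition does not tell us what the operations are.
In ordinary categories, Pirashvili~\cite{Pirashvili} describes the prop of bialgebras by spans of finite sets,
and the prop of commutative Hopf algebras is the category of finitely generated free groups (see~\cite{Habiro}).
Markl~\cite{Markl} constructs a minimal model of the prop of bialgebras in characteristic zero.
When $n=\infty$, the tensor product of coalgebras is cartesian,
and the theorem above identifies the operations with maps between wedges of $m$-spheres.
No such reduction to spaces is available when $m$ and $n$ are both finite.

Several works suggest a geometry of dimension $m+n$.
Bar constructions relate conilpotent homotopy bialgebras to $E_2$-algebras (see Ginot--Yalin~\cite{GY}).
Ayala--Francis~\cite{AF} explain the bar duality of $E_n$-algebras by zero-pointed manifolds,
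whose morphisms combine embeddings with collapse maps.
Powers of the antipode record rotation numbers in Kuperberg's invariants of framed $3$-manifolds~\cite{Kuperberg}.
Johnson-Freyd--Reutter~\cite{JFR} construct Hopf algebras from squares in an $(\infty,3)$-category,
and identify the antipode with a half-turn of the square when all adjoints exist.

\part*{Introduction}

We give the analogue of the little cubes for Hopf algebras.
Throughout the paper, we fix integers $m,n\geq 1$ and we assume that $d=m+n\geq 3$.

The \emph{handle} is the manifold $h=\RR^n\times\RR^m$, with coordinates $(x,y)$.
We define a simplicial prop $\Hand=\Hand_{m,n}$.
An operation with $a$ inputs and $b$ outputs is a diffeomorphism $\varphi:(x,y)\mapsto(x',y')$
from an open subset of $a$ copies of $h$ onto an open subset of $b$ copies of $h$,
together with a homotopy between $d\varphi$ and the identity matrix.
We require that the graph of $\varphi$ be closed,
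that $y'$ be bounded wherever $y$ is,
and that $x$ be bounded wherever $x'$ is.

Little $m$-cubes act by embeddings in the variable $y$ and give a product.
Little $n$-cubes act by collapse maps in the variable $x$ and give a coproduct.
The half-turn of the $(x_1,y_1)$-plane is an antipode,
because Smale's horseshoe can be pulled out of the square.
Our main result is that these operations and relations account for the whole homotopy type of $\Hand$:

\begin{mainthm}\label{Main:Universal}
The handle $h$ is an $(E_m,E_n)$-Hopf algebra in $\Hand_{m,n}$.
For every symmetric monoidal $\infty$-category $\C$, evaluation at $h$ is an equivalence
\begin{equation*}
\Fun^{\otimes}(\Hand_{m,n},\C)\xrightarrow{\ \sim\ }\Hopf_{m,n}(\C)
\end{equation*}
from the $\infty$-category of $\Hand_{m,n}$-algebras to the $\infty$-category of $(E_m,E_n)$-Hopf algebras in $\C$.
\end{mainthm}

Thus $\Hand(a,b)$ is the space of universal operations $H^{\otimes a}\rightarrow H^{\otimes b}$.
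The theorem applies to spectra and to the derived category of any commutative ring.

The groups $O(m)$ and $O(n)$ act on $\Hopf_{m,n}(\C)$ by twisting the product and the coproduct respectively.
The geometry reveals a larger symmetry,
as the cobordism hypothesis does for dualizable objects~\cite{LurieTFT}:

\begin{mainthm}\label{Main:Symmetry}
The action of $O(n)\times O(m)$ on $\Hopf_{m,n}(\C)$ extends to an action of $O(m+n)$, naturally in $\C$.
Moreover, the loop group $\Omega\Gr_n(\RR^{m+n})$ of the Grassmannian acts naturally
on the underlying object of every $(E_m,E_n)$-Hopf algebra,
and its non-identity component acts by the antipode.
\end{mainthm}

For $k\leq\min(m,n)$, the embeddings of $O(k)$ into $O(m+n)$ through $O(m)$ and through $O(n)$ are conjugate by a rotation.
Hence twisting the product by $O(k)$ is coherently the same as twisting the coproduct.
For $k=1$, this refines the familiar isomorphism $H^{op}\simeq H^{cop}$.

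We also obtain representations of diffeomorphism groups.
Let $M$ be a compact smooth $d$-manifold with trivialized tangent bundle and with $\partial M=\partial_-M\amalg\partial_+M$.
Let $\Diff^{fr}(M)$ be the simplicial group of diffeomorphisms $\varphi$ of $M$ which preserve $\partial_-M$,
equipped with a homotopy between $d\varphi$ and the identity matrix.

\begin{mainthm}\label{Main:Handlebodies}
Suppose that $M$ is obtained from a collar on $\partial_-M$ by attaching $g$ handles of index $n$.
Then every $(E_m,E_n)$-Hopf algebra $H$ determines, naturally in $H$,
an object $H(M)\simeq H^{\otimes g}$ with a coherent action of $\Diff^{fr}(M)$.
The object and the action do not depend on the handle decomposition.
\end{mainthm}

For example, let $m=n$ and let $M$ be the complement of two open balls in $\#^g(S^n\times S^n)$.
Then each $(E_n,E_n)$-Hopf algebra gives a local system with fibre $H^{\otimes 2g}$ on $B\Diff^{fr}(M)$.

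\medskip
The difficulty in Theorem~\ref{Main:Universal} is that, in a family of operations,
the image of the core $y=0$ meets the cocore $x'=0$ with arbitrarily complicated tangencies.
The antipode axiom only describes the simplest one.
Our proof does not classify these tangencies.
We reduce the theorem to a statement about the free Hopf algebra on the universal $E_n$-coalgebra.
A scanning argument shows that this statement holds in homology after a bar construction.
We then use the antipode to remove the bar construction.

Two limits of the paper should be stated.
We do not treat $m=n=1$:
a half-turn is invertible, whereas the antipode of an ordinary Hopf algebra need not be~\cite{Takeuchi}.
Our algebras are symmetric monoidal functors of $\infty$-categories,
and we do not discuss their rectification to strict algebras in a model category.

\subsection*{Overall plan}
In Part~1 we construct the prop $\Hand$ and its antipode.
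In Part~2 we prove Theorems~\ref{Main:Universal}, \ref{Main:Symmetry} and~\ref{Main:Handlebodies}.
The scanning argument is carried out in the appendix.

\part{The prop of framed handles}

We fix conventions in~\S\ref{Background} and we define $\Hand$ in~\S\ref{Blocks}.
In~\S\ref{Supports} we show that an operation is determined up to homotopy by its behaviour near a compact set,
and we deduce that $h$ is a Hopf algebra.

\section{Background}\label{Background}

This section collects our conventions on spaces, props and Hopf algebras.
We use the theory of $\infty$-categories as developed in~\cite{HA}.

\subsubsection{Families}
A \emph{parameter space} is a compact convex polytope.
Our geometric spaces are presheaves of sets $F$ on the category of parameter spaces and continuous maps.
An element of $F(Q)$ is a \emph{family over $Q$}.
The homotopy type of $F$ is that of the simplicial set $F(\Delta^\bullet)$.
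A subpresheaf $F'\subset F$ is \emph{open} if, for each family over $Q$,
there is an open set $O\subset Q$ such that a map $Q'\rightarrow Q$ pulls the family back into $F'$
exactly when it lands in $O$.

\begin{lemm}\label{Families}\hspace*{2mm}
\begin{enumerate}
\item
Let $i\mapsto F_i$ be an order-preserving map from a poset $I$ to the open subpresheaves of $F$.
If the poset $\{i\mid p\in F_i\}$ is weakly contractible for every point $p$ of $F$,
then $\hocolim_i F_i\rightarrow F$ is an equivalence.
\item
Let $F'\subset F$.
Suppose we have maps $\theta_\lambda:F(Q)\rightarrow F(Q)$ for continuous $\lambda:Q\rightarrow[0,\infty)$,
natural in $(Q,\lambda)$, which preserve $F'$ and satisfy $\theta_0=\id$.
If each family is sent into $F'$ by $\theta_\lambda$ for all large constants $\lambda$,
then $F'\subset F$ is an equivalence.
\end{enumerate}
\end{lemm}

\begin{proof}
As a presheaf of spaces, $F$ is a colimit of representables.
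Colimits of presheaves are stable under base change and are preserved by passage to the homotopy type.
This reduces~(1) to the case of open subsets of a parameter space,
where it is the Seifert--van Kampen theorem of~\cite[Theorem A.3.1]{HA}.
In~(2), the maps $\theta_\lambda$ deform any finite subcomplex of $F(\Delta^\bullet)$ into $F'(\Delta^\bullet)$,
and the part already in $F'(\Delta^\bullet)$ stays there.
\end{proof}

\subsubsection{Props and little cubes}\label{Cubes}
We take finite sets as the objects of a prop, with disjoint union as tensor product,
and we write $r$ for the set $\{1,\dots,r\}$.
A simplicial prop $\POp$ is regarded as a symmetric monoidal $\infty$-category.
A $\POp$-algebra in $\C$ is a symmetric monoidal functor $\POp\rightarrow\C$.

An \emph{$n$-domain} is an open subset of $I\times\RR^n$, for a finite set $I$.
A $C^1$ map between $n$-domains is \emph{diagonal} if its derivative is everywhere a diagonal matrix with positive diagonal entries.
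In a family of $C^1$ maps, the map and its first derivative are jointly continuous.
We write $\Emb(U',U)$ for the space of diagonal open embeddings.
Evaluation at the origins is an equivalence from $\Emb(r\times\RR^n,U)$
to the space of ordered configurations of $r$ points in $U$.

The prop $\DOp_n(I,J)=\Emb(I\times\RR^n,J\times\RR^n)$ is equivalent to the prop of little $n$-cubes.
So $\DOp_n$-algebras are $E_n$-algebras, and $\DOp_n^{op}$-algebras are $E_n$-coalgebras.
All algebras are unital and all coalgebras are counital.

\subsubsection{Hopf algebras}
An \emph{$(E_m,E_n)$-bialgebra} in $\C$ is an object of
\begin{equation*}
\Alg_{E_m}(\Coalg_{E_n}(\C))\simeq\Coalg_{E_n}(\Alg_{E_m}(\C)).
\end{equation*}
Both sides consist of the functors $\DOp_n^{op}\times\DOp_m\rightarrow\C$ which are coherently symmetric monoidal in each variable,
that is, of the symmetric monoidal functors on $\DOp_n^{op}\otimes\DOp_m$ (see~\cite{GGN} for this tensor product).

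For a coalgebra $C$ and an algebra $B$, the space $\Map(C,B)$ is an $E_1$-monoid under convolution,
$f*g=\mu(f\otimes g)\Delta$, with unit $\eta\epsilon$.
We call $f$ \emph{$*$-invertible} if its component is invertible.
A bialgebra $H$ is a \emph{Hopf algebra} if $\id_H$ is $*$-invertible.
An inverse $S$ is an \emph{antipode}.
Hopf algebras form the full subcategory $\Hopf_{m,n}(\C)$ of bialgebras.
The usual computations, made in the homotopy category of $\C$, give:

\begin{fact}\label{Convolution}
Let $H$ be a Hopf algebra.
\begin{enumerate}
\item
A morphism $f:C\rightarrow H$ of coalgebras in the homotopy category has the $*$-inverse $Sf$.
A morphism $f:H\rightarrow B$ of algebras in the homotopy category has the $*$-inverse $fS$.
\item
If $f:C\rightarrow B$ is $*$-invertible, then the endomorphism $c\otimes b\mapsto c_{(1)}\otimes f(c_{(2)})b$ of $C\otimes B$ is an equivalence.
\item
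If $m\geq 2$, then $\mu,\eta,\Delta,\epsilon,S$ are all morphisms of algebras in the homotopy category.
\end{enumerate}
\end{fact}

\section{Blocks and handles}\label{Blocks}

We define $\Hand$ inside a larger category, whose objects we call blocks.
Blocks are a variant of the zero-pointed manifolds of~\cite{AF}.
There, each end of a manifold is either an entrance or an exit.
The handle has a single end, which has to be shared between these two roles.

\subsubsection{Framed partial diffeomorphisms}
Let $X,X'$ be $d$-manifolds without boundary, with trivialized tangent bundles.
A \emph{framed partial diffeomorphism} from $X$ to $X'$ over $Q$ consists of:
\begin{itemize}
\item
a subspace $\Gamma\subset Q\times X\times X'$ whose projections to $Q\times X$ and to $Q\times X'$ are open embeddings,
and whose fibres are the graphs of $C^1$ diffeomorphisms $\varphi_q$, with $d\varphi:\Gamma\rightarrow GL_d$ continuous;
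\item
a homotopy $\gamma_t:\Gamma\rightarrow GL_d$ from $\gamma_0=1$ to $\gamma_1=d\varphi$, called the \emph{framing}.
\end{itemize}
We compose partial diffeomorphisms as relations, and we multiply their framings pointwise.
This composition is strictly associative and unital.
The inverse relation carries the framing $\gamma_t^{-1}$.
A diagonal partial diffeomorphism between $d$-domains is always given the framing $\gamma_t=(d\varphi)^t$.
This choice is compatible with composition.

\subsubsection{The category of blocks}
A \emph{block} is a manifold $X$ as above, with continuous functions $\rho^-,\rho^+:X\rightarrow[0,\infty)$ whose sum is proper.
A \emph{morphism of blocks} over $Q$ is a framed partial diffeomorphism $\Gamma$ such that:
\begin{enumerate}\renewcommand{\theenumi}{B\arabic{enumi}}
\item\label{B1}
$\Gamma$ is closed in $Q\times X\times X'$;
\item\label{B2}
on any subset of $\Gamma$, if $\rho^+_X$ is bounded then so is $\rho^+_{X'}$,
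and if $\rho^-_{X'}$ is bounded then so is $\rho^-_X$.
\end{enumerate}
Condition~(\ref{B2}) is stable under composition.
To check~(\ref{B1}) for a composite, take points $z_i\mapsto z_i'\mapsto z_i''$ over $q_i$
such that $(q_i,z_i,z_i'')$ converges.
By~(\ref{B2}), both $\rho^+(z_i')$ and $\rho^-(z_i')$ are bounded.
So a subsequence of $z_i'$ converges, and we apply~(\ref{B1}) to the two factors.
We obtain a simplicial category $\Blk$, which is symmetric monoidal under disjoint union.

\subsubsection{The prop and its bialgebra}\label{HandDefinition}
Let $U$ be an $n$-domain and $W$ an $m$-domain.
We make $U\times W$ a block by taking for $\rho^-$ a proper function on $U$ and for $\rho^+$ a proper function on $W$.
The morphisms do not depend on these choices.
We define $\Hand_{m,n}\subset\Blk$ as the full subcategory of the blocks $I\times h$, where $h=\RR^n\times\RR^m$.

A diagonal embedding $\beta:W\rightarrow W'$ gives a morphism $\beta_*:U\times W\rightarrow U\times W'$, namely $(x,y)\mapsto(x,\beta y)$.
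A diagonal embedding $\alpha:U'\rightarrow U$ gives a morphism $\alpha^*:U\times W\rightarrow U'\times W$, namely $(\alpha x',y)\mapsto(x',y)$.
These morphisms commute, and the cartesian product distributes over disjoint unions.
So we have a functor $\DOp_n^{op}\times\DOp_m\rightarrow\Hand$ which makes $h$ an $(E_m,E_n)$-bialgebra.
The composite $\eta\epsilon:h\rightarrow h$ is the empty relation.

Passing to inverse relations and exchanging $x$ with $y$ gives an isomorphism
\begin{equation*}
\Hand_{m,n}^{op}\cong\Hand_{n,m},
\end{equation*}
which exchanges the product with the coproduct.

\section{Supports and the antipode}\label{Supports}

It is convenient to construct homotopies in a larger space, defined by a single properness condition.
The condition is modelled on the crossed mappings used in the dynamics of H\'enon maps~\cite{HO}.
We allow targets of higher index, for use in the appendix.

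\subsubsection{Crossed families}\label{Crossed}
Let $0\leq k\leq m$, let $U$ be an $n$-domain, and let $W$ be an $(m-k)$-domain.
Consider a framed partial diffeomorphism $\Gamma$ from $U\times\RR^m$, with coordinates $(x,y)$,
to $\RR^{n+k}\times W$, with coordinates $(x',y')$.
We call $\Gamma$ \emph{crossed} if its \emph{cross projection}
\begin{equation*}
(q,x',y):\Gamma\rightarrow Q\times\RR^{n+k}\times\RR^m
\end{equation*}
is proper.
A crossed family is closed.
Crossed families form a space $\Cr_k(U,W)$, and the diagonal ones form a subspace $\Cr_k^{\diag}(U,W)$.
Both are covariant for diagonal embeddings of $U$ and of $W$.

The \emph{support} of $\Gamma$ at $q$ is the compact set
\begin{equation*}
K_q=\{(x,y')\in U\times W\mid\varphi_q(x,0)=(0,y')\}.
\end{equation*}
It projects injectively to $U$ and to $W$.
For an open set $\Omega\subset U\times W$, let $\Cr_k[\Omega]$ consist of the families all of whose supports lie in $\Omega$.
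This is an open subpresheaf, by properness.
Let $\Cr_k(\Omega)\subset\Cr_k[\Omega]$ consist of the families such that $(x,y')\in\Omega$ at every point of $\Gamma$.
Note that $\Cr_k(\emptyset)$ is a point.

For $\lambda\geq 0$, let $s_\lambda(u)=u/\sqrt{1+\lambda u^2}$, and apply this map to vectors coordinatewise.
We define the \emph{shrinking} of $\Gamma$ by
\begin{equation*}
\theta_\lambda\Gamma=\{(q,x,y,x',y')\mid(q,x,s_\lambda y,s_\lambda x',y')\in\Gamma\}.
\end{equation*}
It is framed, being the composite of $\Gamma$ with diagonal partial diffeomorphisms.
It is crossed, because proper maps are stable under base change.
It has the same supports as $\Gamma$.
We can also shrink only some of the coordinates of $(x',y)$.

\begin{lemm}\label{Shrinking}
The inclusions
\begin{equation*}
\Blk(U\times\RR^m,\RR^n\times W)\subset\Cr_0(U,W)\qquad\text{and}\qquad\Cr_k(\Omega)\subset\Cr_k[\Omega]
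\end{equation*}
are equivalences.
So is the second inclusion for diagonal families.
\end{lemm}

\begin{proof}
The sets $\Gamma\cap\{|x'|\leq\varepsilon,|y|\leq\varepsilon\}$ are compact,
and their intersection over all $\varepsilon>0$ is the union of the supports.
So if $\Gamma\in\Cr_k[\Omega]$ and $\lambda$ is large,
then $(x,y')$ stays in a compact subset of $\Omega$ on $\theta_\lambda\Gamma$.
Shrinking preserves all the spaces in the statement, and Lemma~\ref{Families}(2) applies.
\end{proof}

\begin{lemm}\label{Splitting}
The union of partial diffeomorphisms gives an equivalence
\begin{equation*}
\hocolim_{(U_1,U_2)}\Cr_k(U_1,W_1)\times\Cr_k(U_2,W_2)\xrightarrow{\ \sim\ }\Cr_k(U,W_1\amalg W_2),
\end{equation*}
where $(U_1,U_2)$ ranges over the pairs of disjoint open subsets of $U$.
The same holds for diagonal families.
\end{lemm}

\begin{proof}
The product on the left is $\Cr_k(\Omega)$, for $\Omega=U_1\times W_1\amalg U_2\times W_2$.
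By Lemma~\ref{Shrinking} we may replace it by $\Cr_k[\Omega]$.
For a point of the right-hand side, the parts of the support over $W_1$ and $W_2$ project to disjoint compact subsets of $U$.
The pairs of disjoint open neighbourhoods of these subsets form a nonempty poset which is closed under intersection.
We conclude by Lemma~\ref{Families}(1).
\end{proof}

\subsubsection{Linear operations}\label{Linear}
Let $G$ be the group of pairs $(g,\gamma)$, where $g\in GL_n\times GL_m$ and $\gamma$ is a path from $1$ to $g$ in $GL_d$.
It is a subgroup of the monoid $\Hand(1,1)$.
It is also the homotopy fibre of $GL_n\times GL_m\rightarrow GL_d$, so that $G\simeq\Omega\Gr_n(\RR^d)$.
Since $d\geq 3$, the group $G$ has two components,
distinguished by the sign of the determinant of $g$ on $\RR^n$.
Let $S\in G$ be the half-turn of the $(x_1,y_1)$-plane, with the path of rotations from angle $0$ to angle $\pi$.
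It lies in the non-identity component.

A point of $\Cr_0(U,W)$ is \emph{transverse} if $\partial x'/\partial x$ is invertible at each point of its support.
The support is then finite.
We give each of its points the sign of $\det(\partial x'/\partial x)$.

\begin{prop}\label{NormalForm}
Every point of $\Cr_0(U,W)$ is homotopic to a transverse point.
Let $\Gamma$ be transverse, with support $\{(u_1,w_1),\dots,(u_r,w_r)\}$.
Let $\alpha:r\times\RR^n\rightarrow U$ and $\beta:r\times\RR^m\rightarrow W$ be diagonal embeddings
centred at the points $u_j$ and $w_j$.
Then $\Gamma$ is homotopic to
\begin{equation*}
U\times\RR^m\xrightarrow{\alpha^*}r\times h\xrightarrow{g_1\amalg\dots\amalg g_r}r\times h\xrightarrow{\beta_*}\RR^n\times W,
\end{equation*}
where $g_j=\id$ at the positive points and $g_j=S$ at the negative points.
\end{prop}

\begin{proof}
The map $x':\Gamma\cap\{y=0\}\rightarrow\RR^n$ is a $C^1$ map between $n$-manifolds, so it has a regular value.
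A translation of $x'$ moves this value to $0$ and makes $\Gamma$ transverse.

Now let $\Gamma$ be transverse.
Shrinking does not change the derivatives along the support,
and it splits $\Gamma$ into elements of $\Cr_0(\alpha_j(\RR^n),\beta_j(\RR^m))$.
So we may assume that $U=\RR^n$, that $W=\RR^m$, and that the support is the origin.
The cross projection is proper, and it is a local diffeomorphism at the only preimage of $0$.
After further shrinking, it is therefore a diffeomorphism.
This means that $\Gamma$ is the graph of a $C^1$ map $F:(x',y)\mapsto(x,y')$, defined on $\RR^d$, with $F(0)=0$.

For $0<\delta\leq 1$, the dilate $\delta^{-1}\Gamma$ is the graph of $v\mapsto F(\delta v)/\delta$.
We frame it by $\gamma_t(\delta v)$.
This extends to a crossed family over $0\leq\delta\leq 1$,
whose value at $\delta=0$ is the linear map $d\varphi(0)$ with a framing independent of the point.
A linear automorphism is crossed as soon as its block $\partial x'/\partial x$ is invertible.
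Write $d\varphi(0)$ as a product of a block lower unipotent, a block diagonal and a block upper unipotent matrix,
and contract the unipotent factors.
This leads to an element of $G$, whose component is given by the sign.
\end{proof}

\begin{prop}\label{Antipode}
The bialgebra $h$ is a Hopf algebra, with antipode $S$.
\end{prop}

\begin{proof}
For $-1\leq c\leq 1$, consider the H\'enon diffeomorphisms $\varphi_c^{\pm}$ of $\RR^d$ given by
\begin{equation*}
x_1'=\pm(x_1^2-c)-y_1,\qquad y_1'=x_1,
\end{equation*}
the other coordinates being unchanged.
If $x'$ and $y$ are bounded, then so are $x$ and $y'$.
The Jacobian determinant is $1$ and $[-1,1]\times\RR^d$ is contractible, so both families admit framings.
We obtain two homotopies in $\Cr_0(\RR^n,\RR^m)\simeq\Hand(1,1)$.

For $c=-1$ the support is empty, so $\varphi_{-1}^{\pm}\simeq\eta\epsilon$.
For $c=1$ the support consists of two transverse points of opposite signs,
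with $x_1=y_1'=-1$ and $x_1=y_1'=1$.
By Proposition~\ref{NormalForm}, we have $\varphi_1^+\simeq\mu(S\otimes\id)\Delta$ and $\varphi_1^-\simeq\mu(\id\otimes S)\Delta$.
\end{proof}

\part{The universal property and its consequences}

In~\S\ref{Free} we reduce Theorem~\ref{Main:Universal} to an approximation theorem for free Hopf algebras.
We establish an algebraic criterion in~\S\ref{Criterion}, and we apply it in~\S\ref{Approximation} to prove the approximation theorem.
Theorems~\ref{Main:Symmetry} and~\ref{Main:Handlebodies} are proved in~\S\ref{Applications}.

\section{Free Hopf algebras}\label{Free}

Following the idea of Takeuchi's construction~\cite{Takeuchi},
we obtain a candidate for the free Hopf algebra on a coalgebra by adjoining a convolution inverse to a free algebra.
We call a symmetric monoidal $\infty$-category \emph{presentable} if its underlying $\infty$-category is presentable
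and its tensor product preserves colimits in each variable.
A morphism $X\rightarrow Y$ is an \emph{epimorphism} if each map $\Map(Y,Z)\rightarrow\Map(X,Z)$ is an inclusion of components.

\subsubsection{The algebras $T(C)$ and $L(C)$}\label{Localization}
Let $C$ be an $E_n$-coalgebra in a presentable $\C$, and let $T(C)$ be the free $E_m$-algebra on $C$.
The forgetful functor from coalgebras is symmetric monoidal and creates colimits.
Hence $T(C)$ is also the free bialgebra on the coalgebra $C$.

The functor which sends an $E_m$-algebra $B$ to the space of $*$-invertible maps $C\rightarrow B$ is accessible and preserves limits.
So it is corepresented by an $E_m$-algebra $L(C)$.
By construction, $T(C)\rightarrow L(C)$ is an epimorphism of $E_m$-algebras.
The construction $L$ commutes with colimit-preserving symmetric monoidal functors,
because their right adjoints are lax monoidal and the adjunction respects convolution.

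\begin{lemm}\label{Epimorphisms}
Let $\M$ be a symmetric monoidal $\infty$-category with pushouts, and let $u:X\rightarrow Y$ and $v:X\rightarrow Z$ be morphisms.
\begin{enumerate}
\item
Suppose that $u,v$ are morphisms of $E_k$-coalgebras and that $u$ is an epimorphism in $\M$.
Then $u$ is an epimorphism of coalgebras.
If $v$ factors through $u$ in $\M$, then it does so as a morphism of coalgebras.
\item
Suppose that $u,v$ are morphisms of $E_k$-algebras and that all the powers $u^{\otimes r}$ are epimorphisms in $\M$.
If $v$ factors through $u$ in $\M$, then it does so as a morphism of algebras.
\end{enumerate}
\end{lemm}

\begin{proof}
The morphism $u$ is an epimorphism if and only if $Y\rightarrow Y\amalg_XY$ is an equivalence.
In this case, $v$ factors through $u$ if and only if $Z\rightarrow Y\amalg_XZ$ is an equivalence.
This proves~(1), since pushouts of coalgebras are formed in $\M$.

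For~(2) we use endomorphism operads of diagrams, in the manner of~\cite[\S 6]{Fresse}.
A factorization gives a diagram $D=\{X\rightarrow Y\rightarrow Z\}$, which restricts to $D'=\{Y\leftarrow X\rightarrow Z\}$.
A fibre of $\Map(D^{\otimes r},D)\rightarrow\Map(D'^{\otimes r},D')$
is the space of paths between two points in a fibre of $\Map(Y^{\otimes r},Z)\rightarrow\Map(X^{\otimes r},Z)$.
It is therefore contractible.
So $D$ and $D'$ have the same endomorphism operad, and the $E_k$-structure of $D'$ extends to $D$.
\end{proof}

\subsubsection{The universal coalgebra}
We write $\Sp$ for the $\infty$-category of spaces and $\PSh$ for presheaves of spaces, equipped with Day convolution.
We omit Yoneda embeddings from the notation.
Let $\V=\PSh(\DOp_n^{op})$, and let $C_0\in\V$ be the generating coalgebra.
For a presentable $\C$, evaluation at $C_0$ identifies colimit-preserving symmetric monoidal functors $\V\rightarrow\C$
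with $E_n$-coalgebras in $\C$ (see~\cite[\S 4.8.1]{HA}).
In the same way, such functors on $\PSh(\Hand)$ are $\Hand$-algebras.

The coalgebra $h$ is a functor $i:\DOp_n^{op}\rightarrow\Hand$, which induces an adjunction
\begin{equation*}
i_!:\V\rightleftarrows\PSh(\Hand):i^*.
\end{equation*}
Both functors preserve colimits, $i_!$ is symmetric monoidal, and $i^*$ is lax symmetric monoidal.
The unit $C_0\rightarrow i^*h$ is adjoint to $\id_h$, so it is $*$-invertible by Proposition~\ref{Antipode}.
We obtain morphisms of $E_m$-algebras
\begin{equation*}
\ell_b:L(C_0)^{\otimes b}\rightarrow(i^*h)^{\otimes b}\rightarrow i^*(h^{\otimes b}).
\end{equation*}
The value of the last functor at $a$ is $\Hand(a,b)$.

\begin{thm}[Approximation theorem]\label{ApproximationTheorem}
If $m\geq 2$, then $\ell_b$ is an equivalence for every $b\geq 0$.
\end{thm}

The proof occupies~\S\S\ref{Criterion}--\ref{Approximation}.
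We first explain why this statement is sufficient.

\begin{proof}[Proof of Theorem~\ref{Main:Universal}]
The duality of~\S\ref{HandDefinition} shows that the assertion for $(m,n)$ and $\C$
is equivalent to the assertion for $(n,m)$ and $\C^{op}$.
So we may assume $m\geq 2$.
We may also assume that $\C$ is presentable.
Indeed, $\C$ embeds into $\PSh(\C)$, in a larger universe if necessary,
and on both sides the objects in $\C$ are singled out by their underlying object.

By Theorem~\ref{ApproximationTheorem}, the lax monoidal structure of $i^*$ is invertible on representables.
As $i^*$ preserves colimits, it is a symmetric monoidal functor.
The unit and counit of the adjunction $(i_!,i^*)$ are monoidal transformations.
Therefore precomposition with $i^*$ is left adjoint to the forgetful functor
\begin{equation*}
\Fun^{\otimes}(\Hand,\C)\rightarrow\Coalg_{E_n}(\C),
\end{equation*}
which is precomposition with $i_!$.
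Let $C$ be a coalgebra, and let $A(C)$ be the Hopf algebra underlying the free $\Hand$-algebra on $C$.
Since $\ell_1$ is an equivalence, the unit $C\rightarrow A(C)$ identifies the $E_m$-algebra $A(C)$ with $L(C)$.

We claim that $A(C)$ is the free Hopf algebra on $C$.
The bialgebra morphism $T(C)\rightarrow A(C)$ is an epimorphism of $E_m$-algebras.
If $H$ is a Hopf algebra, then every bialgebra morphism $T(C)\rightarrow H$ factors through $L(C)$ as a morphism of algebras,
by Fact~\ref{Convolution}(1).
Lemma~\ref{Epimorphisms}(1), applied in $\M=\Alg_{E_m}(\C)$, now gives
\begin{equation*}
\Map_{\Hopf}(A(C),H)\simeq\Map_{\mathrm{Bialg}}(T(C),H)\simeq\Map_{\Coalg}(C,H),
\end{equation*}
as claimed.

Tensor powers preserve geometric realizations.
Hence coalgebras, bialgebras and $\Hand$-algebras have geometric realizations, computed in $\C$.
The same holds for Hopf algebras, because a bialgebra is a Hopf algebra exactly when
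its natural endomorphism $a\otimes b\mapsto a_{(1)}\otimes a_{(2)}b$ is an equivalence.
So the forgetful functors from $\Hand$-algebras and from Hopf algebras to coalgebras
are conservative right adjoints which preserve geometric realizations.
By the Barr--Beck--Lurie theorem they are monadic.
The claim says that evaluation at $h$ identifies the two monads, so it is an equivalence~\cite[Corollary 4.7.3.16]{HA}.
\end{proof}

\section{Removing the bar construction}\label{Criterion}

The bar construction does not detect equivalences between algebras which are not connected.
We show here how an antipode compensates for this defect.

\subsubsection{Functors on domains}\label{Domains}
Let $\Dom$ be the \emph{ordinary} category of $n$-domains and diagonal open embeddings, with disjoint union as tensor product.
Let $\mathcal{D}(\ZZ)$ be the derived $\infty$-category of abelian groups.
We equip
\begin{equation*}
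\V'=\Fun(\Dom,\Sp)\qquad\text{and}\qquad\W=\Fun(\Dom,\mathcal{D}(\ZZ))
\end{equation*}
with Day convolution.
Each morphism of $\Dom$ is an isomorphism onto its image, so that
\begin{equation*}
(F_1\otimes F_2)(U)\simeq\hocolim_{(U_1,U_2)}F_1(U_1)\times F_2(U_2)
\end{equation*}
in $\V'$, the colimit being taken over the pairs of disjoint open subsets of $U$.
The unit $\unit$ of $\V'$ is terminal, so algebras in $\V'$ are uniquely augmented.

Singular chains give a colimit-preserving symmetric monoidal functor $\ZZ[-]:\V'\rightarrow\W$.
A morphism of $\V'$ which is inverted by $\ZZ[-]$ is a \emph{homology equivalence}.
We give $\W$ the objectwise $t$-structure.
Connectivities add under the tensor product.
For an augmented $E_1$-algebra $B$, we write $\Br B=\unit\otimes_B\unit$.
We call an augmented algebra in $\W$ \emph{connected} if its augmentation ideal is $1$-connective.

\begin{lemm}\label{Nakayama}
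A morphism $B\rightarrow B'$ of connected augmented algebras in $\W$ is an equivalence if $\Br B\rightarrow\Br B'$ is.
\end{lemm}

\begin{proof}
Let $N$ be the cofibre of the map of augmentation ideals $I\rightarrow I'$.
Suppose that $N\neq 0$, and let $c$ be minimal such that $\pi_cN\neq 0$.
The skeletal filtration of $\Br B$ has the quotients $(\Sigma I)^{\otimes j}$.
For $j\geq 2$, the cofibre of $(\Sigma I)^{\otimes j}\rightarrow(\Sigma I')^{\otimes j}$ is $(c+3)$-connective.
So the cofibre of $\Br B\rightarrow\Br B'$ has $\pi_{c+1}=\pi_cN\neq 0$.
\end{proof}

\begin{prop}\label{Rigidity}
Let $m\geq 2$.
Let $u:T\rightarrow A$ be a morphism of connective $(E_m,E_n)$-bialgebras in $\W$,
and let $T\rightarrow L\rightarrow A$ be a factorization of $u$ in connective $E_m$-algebras.
Assume that:
\begin{enumerate}
\item $A$ is a Hopf algebra;
\item $\Br T\rightarrow\Br A$ is an equivalence, and $A\otimes_T\unit\rightarrow\unit$ is an isomorphism on $\pi_0$;
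\item $T\rightarrow L$ is an epimorphism of $E_m$-algebras, and $L\rightarrow A$ is an isomorphism on $\pi_0$.
\end{enumerate}
Then $L\rightarrow A$ is an equivalence.
\end{prop}

\begin{proof}
\emph{Step 1: the map $\unit\rightarrow A\otimes_T\unit$ is an equivalence.}
By Dunn additivity~\cite[Theorem 5.1.2.2]{HA}, we may regard $T$ and $A$ as algebras in the category of augmented $E_1$-algebras.
The map $\unit\simeq T\otimes_T\unit\rightarrow A\otimes_T\unit$ is then the realization of a simplicial morphism of augmented $E_1$-algebras
$T\otimes T^{\otimes\bullet}\rightarrow A\otimes T^{\otimes\bullet}$.
The functor $\Br$ preserves tensor products and realizations, so it inverts this map.
The algebra $A\otimes_T\unit$ is connected by~(2), and Lemma~\ref{Nakayama} applies.

\emph{Step 2: the product $A\otimes_TA\rightarrow A$ is an equivalence.}
Let $\Ind=A\otimes_T-$ be the left adjoint of the restriction functor $\Res$ from left $A$-modules to left $T$-modules.
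We make a tensor product of modules into a module by means of the coproduct.
Since $u$ is a morphism of bialgebras, $\Res$ preserves this tensor product.
The map $N\otimes\Res A\rightarrow\Res\Ind N\otimes\Res A$ given by the unit is therefore adjoint to a map
\begin{equation*}
p_N:\Ind(N\otimes\Res A)\rightarrow\Ind N\otimes A.
\end{equation*}
Suppose that $N=T\otimes X$ is free.
The map $t\otimes z\otimes a\mapsto t_{(1)}\otimes z\otimes u(t_{(2)})a$
identifies the free $T$-module on $X\otimes A$ with $N\otimes\Res A$, by Fact~\ref{Convolution}(1) and~(2).
Under this identification, $p_N$ becomes $a'\otimes z\otimes a\mapsto a'_{(1)}\otimes z\otimes a'_{(2)}a$,
which is an equivalence because $A$ is a Hopf algebra.
Both sides preserve colimits in $N$, so $p_N$ is always an equivalence.

Take $N=\unit$.
The composite of the unit $A\rightarrow A\otimes_TA$ with $p_{\unit}$ is the map $\unit\otimes A\rightarrow(A\otimes_T\unit)\otimes A$,
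which is an equivalence by Step~1.
So $A\rightarrow A\otimes_TA$ is an equivalence, and so is the product, which is a retraction of it.
It follows that $\Res$ is fully faithful.
Its image consists of the modules $N$ such that $N\rightarrow A\otimes_TN$ is an equivalence.
We call these modules \emph{local}.

\emph{Step 3: the $T$-module $L$ is local.}
The action of $\pi_0T$ on $\pi_jL$ factors through $\pi_0L\cong\pi_0A$.
So each $\pi_jL$ is local, and hence so is each Postnikov truncation of $L$.
The functor $A\otimes_T-$ preserves connectivity.
Therefore the cofibre of $L\rightarrow A\otimes_TL$ is $j$-connective for every $j$, and it vanishes.

\emph{Step 4: construction of an inverse.}
For an $E_1$-algebra $B$, the space of $E_1$-morphisms $A\rightarrow B$
is the space of $(A,B)$-bimodule structures on the right $B$-module $B$ (see~\cite[\S 4.8.5]{HA}).
By Step~2, restriction from $(A,B)$-bimodules to $(T,B)$-bimodules is fully faithful,
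and its image consists of the bimodules which are local as left modules.
Hence $u$ is an epimorphism of $E_1$-algebras, and by Step~3 the morphism $T\rightarrow L$ factors through $u$.
The powers $u^{\otimes r}$ are epimorphisms for the same reason,
since $A^{\otimes r}\otimes_{T^{\otimes r}}A^{\otimes r}\simeq(A\otimes_TA)^{\otimes r}$.

We apply Lemma~\ref{Epimorphisms}(2) to $E_{m-1}$-algebras in $\Alg_{E_1}(\W)$.
It gives a morphism of $E_m$-algebras $A\rightarrow L$ under $T$.
The composite $L\rightarrow A\rightarrow L$ is homotopic to the identity, because $T\rightarrow L$ is an epimorphism of $E_m$-algebras.
The composite $A\rightarrow L\rightarrow A$ is homotopic to the identity, because $u$ is an epimorphism of $E_1$-algebras.
\end{proof}

\section{Proof of the approximation theorem}\label{Approximation}

We assume $m\geq 2$ in this section.
The support of an operation need not be finite, and its parts need not be separated by disjoint cubes.
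For this reason we work with all $n$-domains, in the category $\V'$, and we return to $\V$ at the end.

\subsubsection{The geometric Hopf algebra}\label{Geometric}
Consider the functors
\begin{align*}
R&:\DOp_n^{op}\rightarrow\V',& R(r)(U)&=\Emb(r\times\RR^n,U),\\
\Phi&:\Hand\rightarrow\V',& \Phi(b)(U)&=\Blk(U\times\RR^m,b\times h).
\end{align*}
Disjoint union makes them lax symmetric monoidal, by the universal property of Day convolution~\cite[\S 2.2.6]{HA}.
Both preserve the unit, and both are in fact symmetric monoidal.
For $\Phi$, this follows from Lemmas~\ref{Shrinking} and~\ref{Splitting}.
For $R$, we replace embeddings by configurations and we apply Lemma~\ref{Families}(1) as in the proof of Lemma~\ref{Splitting}.
We keep the letters $R$ and $\Phi$ for the colimit-preserving extensions to $\V$ and $\PSh(\Hand)$.

The map $\alpha\mapsto\alpha^*$ defines a monoidal transformation $R\rightarrow\Phi i_!$.
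Set $C=R(C_0)$ and $A=\Phi(h)$.
Then $A$ is a Hopf algebra in $\V'$, and $C\rightarrow A$ is a morphism of coalgebras.
Writing $T=T(C)$ and $L=L(C)$, we obtain morphisms of $E_m$-algebras
\begin{equation*}
T\rightarrow L\rightarrow A,
\end{equation*}
whose composite is a morphism of bialgebras.

\begin{lemm}\label{Components}
For every $n$-domain $U$, the map $\pi_0L(U)\rightarrow\pi_0A(U)$ is a bijection,
and the space $(A\otimes_T\unit)(U)$ is connected.
\end{lemm}

\begin{proof}
We apply~\S\ref{Localization} to the functor $\pi_0$, with values in set-valued functors on $\Dom$.
It shows that $\pi_0L$ is the commutative algebra generated by two maps $f,\bar f:\pi_0C\rightarrow\pi_0L$,
subject to $f*\bar f=\bar f*f=\eta\epsilon$.
So every element of $\pi_0L(U)$ is represented by a finite configuration in $U$ whose points are labelled by $f$ or $\bar f$.
The element depends only on the isotopy class of the labelled configuration.

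Suppose that a component of $U$ contains both labels.
After an isotopy, two points with different labels lie in a cube which contains no other point.
The relations allow us to delete them.
Thus every element has a representative with a single kind of label in each component.
Such configurations are classified by their signed numbers of points,
and we obtain a surjection $\ZZ[\pi_0U]\rightarrow\pi_0L(U)$.

The map $L\rightarrow A$ sends $\bar f$ to $Sf$, by uniqueness of inverses.
So $\pi_0L(U)\rightarrow\pi_0A(U)$ is surjective, by Proposition~\ref{NormalForm}.
Given a point $\Gamma$ of $A(U)$, restrict its cross projection to the part of $\Gamma$ above a component of $U$,
and take the degree of this proper map.
This defines a homotopy invariant $\pi_0A(U)\rightarrow\ZZ[\pi_0U]$.
A label $f$ contributes $1$ and a label $\bar f$ contributes $-1$.
The composite
\begin{equation*}
\ZZ[\pi_0U]\rightarrow\pi_0L(U)\rightarrow\pi_0A(U)\rightarrow\ZZ[\pi_0U]
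\end{equation*}
is therefore the identity, and all three maps are bijections.

Finally, $\pi_0(A\otimes_T\unit)(U)$ is a quotient of $\pi_0A(U)$ in which adding a point labelled $f$ does not change the class.
It has a single element.
\end{proof}

\begin{lemm}\label{Scanning}
The morphism $\Br T\rightarrow\Br A$ is a homology equivalence.
\end{lemm}

This lemma is proved in the appendix.

\begin{proof}[Proof of Theorem~\ref{ApproximationTheorem}]
By Lemmas~\ref{Components} and~\ref{Scanning}, the morphisms $\ZZ[T]\rightarrow\ZZ[L]\rightarrow\ZZ[A]$
satisfy the assumptions of Proposition~\ref{Rigidity}.
So $L\rightarrow A$ is a homology equivalence.
Hence so is $L^{\otimes b}\rightarrow A^{\otimes b}\simeq\Phi(h^{\otimes b})$, for every $b$.

We now return to $\V$.
There is a natural equivalence $R(F)(a\times\RR^n)\simeq F(a)$ for $F\in\V$:
it holds for representables, and both sides preserve colimits.
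Consider the transformation of lax symmetric monoidal functors
\begin{equation*}
\kappa:Ri^*\rightarrow\Phi i_!i^*\rightarrow\Phi.
\end{equation*}
On $h^{\otimes b}$, and at a domain $U$, it is the composition map
\begin{equation*}
\int^{r\in\DOp_n}\Emb(r\times\RR^n,U)\times\Hand(r,b)\rightarrow\Blk(U\times\RR^m,b\times h).
\end{equation*}
This map is an equivalence for $U=a\times\RR^n$, by the Yoneda lemma.
We have $R(L(C_0))\simeq L$, and $\kappa\circ R(\ell_1)$ is the morphism of algebras $L\rightarrow A$ which extends $C\rightarrow A$.
As $\kappa$ is monoidal, $\kappa\circ R(\ell_b)$ is its $b$th tensor power.
We conclude that
\begin{equation*}
\ell_b(a):L(C_0)^{\otimes b}(a)\rightarrow\Hand(a,b)
\end{equation*}
induces an isomorphism on integral homology, for all $a$ and $b$.

The map $\ell_b(a)$ is obtained by applying $\Map(C_0^{\otimes a},-)$ to a morphism of algebras.
So it is a morphism of convolution monoids.
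By Proposition~\ref{NormalForm}, every morphism $h^{\otimes a}\rightarrow h^{\otimes b}$ is homotopic to a composite
of tensor products of permutations and of $\mu,\eta,\Delta,\epsilon,S$.
By Fact~\ref{Convolution}(3) and~(1), it is $*$-invertible.
Thus the target of $\ell_b(a)$ is group-like.
So is the source, since $\ell_b(a)$ is bijective on $\pi_0$.
The components of a group-like monoid are simple spaces, so the homology isomorphism $\ell_b(a)$ is an equivalence.
\end{proof}

Together with the appendix, this completes the proof of Theorem~\ref{Main:Universal}.

\section{Symmetries and handlebodies}\label{Applications}

By Theorem~\ref{Main:Universal}, any structure on the prop $\Hand$ is inherited by all Hopf algebras.
We apply this remark to changes of trivialization and to cobordisms.

\begin{proof}[Proof of Theorem~\ref{Main:Symmetry}]
The second assertion follows from~\S\ref{Linear} and Proposition~\ref{Antipode}.
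For the first one, we construct an action of $GL_d\simeq O(d)$ on the symmetric monoidal $\infty$-category $\Hand$.

Define a category object $\Hand'$ in simplicial sets as follows.
An object over $Q$ is a finite set $I$ with a continuous map $\xi:Q\times I\rightarrow GL_d$,
which we regard as a constant trivialization of the tangent bundle of each component of $I\times h$.
Morphisms are defined as in $\Hand$, except that the framing ends at $\gamma_1=\xi'^{-1}\,d\varphi\,\xi$.
The group $GL_d$ acts by $\xi\mapsto\xi g^{-1}$ and $\gamma_t\mapsto g\gamma_tg^{-1}$.
This action strictly preserves composition and disjoint union.

The map which sends a morphism to its source and target is a Kan fibration.
Indeed, families glue along finite closed covers, so a horn of morphisms is a family $(\Gamma,\gamma)$ over a topological horn.
Let $\xi,\xi'$ be extensions of its source and target to the simplex.
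Choose a homotopy $r_t$, relative to the horn, from a retraction $r_0$ onto the horn to the identity $r_1$.
A filler is given at $q$ by the relation $\Gamma_{r_0q}$, with the framing
\begin{equation*}
\xi'(r_tq)^{-1}\,\xi'(r_0q)\,\gamma_t\,\xi(r_0q)^{-1}\,\xi(r_tq).
\end{equation*}
So the nerve of $\Hand'$ is a Segal space, whose mapping spaces are the fibres of this fibration.
It defines a symmetric monoidal $\infty$-category with an action of $GL_d$.
The inclusion $\Hand\subset\Hand'$ given by $\xi=1$ is fully faithful.
It is essentially surjective, because the identity or a coordinate reflection of $h$
can be framed so as to give an isomorphism $(h,1)\cong(h,\xi)$.

The same construction, applied to framed embeddings of copies of $\RR^n$ and of $\RR^m$,
gives the usual actions of $GL_n$ on $\DOp_n$ and of $GL_m$ on $\DOp_m$.
The functor of~\S\ref{HandDefinition} extends to these models by taking block sums of trivializations and of framings.
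It is then equivariant for $GL_n\times GL_m$.
So our action extends the usual one.
\end{proof}

\begin{prop}\label{Cobordism}
Let $M$ be as in Theorem~\ref{Main:Handlebodies}, and let $X$ be its interior.
Choose a function $F:X\rightarrow\RR$ which tends to $\pm\infty$ at $\partial_\pm M$, and set $\rho^\pm=\max(\pm F,0)$.
Then the block $X$ is equivalent to $g\times h$ in the $\infty$-category $\Blk$.
\end{prop}

\begin{proof}
The morphisms to and from $X$ do not depend on $F$.
We take for $F$ a Morse function with $g$ critical points, all of index $n$ and of critical value $0$.
Choose Morse charts $F=|y|^2-|x|^2$, oriented compatibly with the trivialization.
Choose a complete flow $\psi_t$ along which $F$ strictly decreases away from the critical points,
and which is given by $\psi_t(x,y)=(e^tx,e^{-t}y)$ in the charts.
We use the same formula to define a flow on $g\times h$.

For small $\delta$ and $\varepsilon$, the charts contain the compact regions $\{|F|\leq\delta,\ |x||y|\leq\varepsilon\}$.
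The flow identifies $\{F\geq\delta\}$ and $\{F\leq-\delta\}$ with products of level sets and half-lines.
So the charts extend to a flow-equivariant diffeomorphism
\begin{equation*}
\iota:N\rightarrow g\times\{|x||y|<\varepsilon\}\subset g\times h,
\end{equation*}
where $N\subset X$ is an invariant neighbourhood of the stable and unstable manifolds.
On a subset of $N$, the function $\rho^-$ is bounded exactly when $|x|$ is, and $\rho^+$ is bounded exactly when $|y|$ is.
The components of $N$ are contractible, so we can choose a framing of $\iota$.

Let $\chi$ be a smooth function of $|x||y|$ with values in $[0,1]$,
equal to $1$ near $|x||y|=0$, and positive exactly where $|x||y|<\varepsilon/2$.
We extend it by zero to an invariant function on $X$ and on $g\times h$.
Set $\chi_s=1-s+s\chi$ for $0\leq s\leq 1$.
On either block, consider the partial diffeomorphisms
\begin{equation*}
\Gamma_s:z\mapsto\psi_{-\log\chi_s(z)}(z),\qquad\text{defined where $\chi_s(z)>0$.}
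\end{equation*}
We frame them by the derivatives of $z\mapsto\psi_{-t\log\chi_s(z)}(z)$, $0\leq t\leq 1$.
This family satisfies~(\ref{B2}), because $\rho^+$ decreases and $\rho^-$ increases along the flow.
It satisfies~(\ref{B1}) as well.
Indeed, if $z_i\rightarrow z$ and $\chi_{s_i}(z_i)\rightarrow 0$, then $z$ lies on no stable manifold,
and $\rho^-$ tends to infinity on the images of the points $z_i$.
So $\Gamma_1$ is homotopic to $\Gamma_0=\id$, in $X$ and in $g\times h$.

The same verifications show that $e=\iota\Gamma_1:X\rightarrow g\times h$ and $e'=\Gamma_1\iota^{-1}:g\times h\rightarrow X$ are morphisms of blocks.
We have $e'e=\Gamma_1\Gamma_1$ in $X$.
In $g\times h$, the morphisms $ee'$ and $\Gamma_1\Gamma_1$ have the same underlying relation.
Their framings agree at the origins, onto which their common domain deformation retracts, so these framings are homotopic.
Thus $e$ and $e'$ are inverse equivalences.
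\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main:Handlebodies}]
Let $\overline{\Hand}\subset\Blk$ be the full subcategory of the blocks which are equivalent to an object of $\Hand$.
The inclusion $\Hand\subset\overline{\Hand}$ is an equivalence.
By Theorem~\ref{Main:Universal}, a Hopf algebra $H$ therefore defines a symmetric monoidal functor on $\overline{\Hand}$, naturally in $H$.
By Proposition~\ref{Cobordism}, the block $X$ belongs to $\overline{\Hand}$, and its image $H(M)$ is equivalent to $H^{\otimes g}$.
The simplicial group $\Diff^{fr}(M)$ acts on the block $X$, and hence on $H(M)$.
No handle decomposition enters the definition of $X$ or of this action.
\end{proof}

\renewcommand{\thesection}{\Alph{section}}
\setcounter{section}{0}
\part*{Appendix: scanning}

\section{Bar constructions of spaces of crossed families}

We prove Lemma~\ref{Scanning}.
We show that a bar construction raises the index of the target handle by one,
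and we compute the result for a target of top index.
The method is the scanning argument of Segal~\cite{Segal},
in the form used by Galatius--Randal-Williams for spaces of submanifolds~\cite{GRW}.

\subsubsection{The algebras $T_k$ and $A_k$}
For $0\leq k\leq m$, we consider the objects
\begin{equation*}
T_k=\Cr_k^{\diag}(-,\RR^{m-k})\quad\subset\quad A_k=\Cr_k(-,\RR^{m-k})
\end{equation*}
of $\V'$.
Let $\mathsf{Int}$ be the simplicial category of finite disjoint unions of open intervals,
whose morphisms are the diagonal embeddings defined on a union of components.
It is equivalent to the ordinary prop of augmented associative algebras.
For $k<m$, we have a functor $J\mapsto\Cr_k(-,J\times\RR^{m-k-1})$ on $\mathsf{Int}$:
a morphism discards the part of $\Gamma$ above the components where it is undefined.
This functor is symmetric monoidal by Lemma~\ref{Splitting}, and so is its diagonal version.
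Thus $T_k\rightarrow A_k$ is a morphism of augmented $E_1$-algebras.

\begin{lemm}\label{Bottom}
The morphism $T_0\rightarrow A_0$ is equivalent to the morphism of $E_1$-algebras underlying $T\rightarrow A$.
\end{lemm}

\begin{proof}
For $k=0$, functoriality in $W$ makes $T_0\rightarrow A_0$ a morphism of $E_m$-algebras,
and $A\rightarrow A_0$ is an equivalence of $E_m$-algebras by Lemma~\ref{Shrinking}.
If $\Gamma\in T_0(U)$, then its cross projection is a proper local homeomorphism to $Q\times\RR^d$.
It is therefore a trivial finite covering.
The $j$th sheet has the form $(\alpha_jx',y)\mapsto(x',\beta_jy)$, for diagonal embeddings $\alpha_j$ and $\beta_j$.
The injectivity of the two projections of $\Gamma$ means that the $\alpha_j$ have disjoint images, and so have the $\beta_j$.
Hence
\begin{equation*}
T_0(U)=\coprod_{r\geq 0}\DOp_m(r,1)\times_{\Sigma_r}\Emb(r\times\RR^n,U).
\end{equation*}
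The group $\Sigma_r$ acts freely, and $\Emb(r\times\RR^n,-)\simeq C^{\otimes r}$.
So $T_0$ is the free $E_m$-algebra on $C$, and its inclusion in $A_0$ extends the map $C\rightarrow A$.
\end{proof}

\begin{lemm}\label{Delooping}
For $k<m$ and for every $U$, the map $(\Br T_k)(U)\rightarrow(\Br A_k)(U)$
is equivalent to the inclusion $T_{k+1}(U)\subset A_{k+1}(U)$.
\end{lemm}

\begin{proof}
Write $(x',t,y'')\in\RR^{n+k}\times\RR\times\RR^{m-k-1}$ for the coordinates of the target.
The space $Y=A_{k+1}(U)$ consists of the families which are proper over $(q,x',t,y)$.

\emph{The bar construction as a colimit over cuts.}
Let $\Pi$ be the set of the finite sequences $\sigma=((p_0,t_0),\dots,(p_r,t_r))$ in $\RR^{n+k}\times\RR$,
with $r\geq 0$ and $t_0<\dots<t_r$.
We make it a poset with an arrow from $\sigma$ to each of its nonempty subsequences.
The functor $\Pi\rightarrow\Delta^{op}$ which sends $\sigma$ to $[r]$ is cofinal.
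Indeed, its comma category at $[s]$ is the poset of simplices of a nonempty simplicial complex,
whose simplices are the sequences $\sigma$ with weakly increasing labels in $[s]$.
Any finite subcomplex can be coned off by a vertex with large $t$ and with label $s$.

Let $J_\sigma=(t_0,t_r)\setminus\{t_1,\dots,t_{r-1}\}$.
The partially defined inclusions make $\sigma\mapsto J_\sigma$ a functor to $\mathsf{Int}$.
It is the pullback to $\Pi$ of the simplicial bar construction on the generating augmented algebra of $\mathsf{Int}$.
Hence
\begin{equation*}
(\Br A_k)(U)\simeq\hocolim_{\sigma\in\Pi}B(\sigma),\qquad B(\sigma)=\Cr_k(U,J_\sigma\times\RR^{m-k-1}).
\end{equation*}
Let $Y(\sigma)\subset Y$ consist of the families with no point at which $t\in\{t_0,\dots,t_r\}$.
Let $Y[\sigma]\subset Y$ consist of the families with no point at which $y=0$ and $(x',t)$ is a term of $\sigma$.
We have maps
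\begin{equation*}
\hocolim_\Pi B(\sigma)\leftarrow\hocolim_\Pi Y(\sigma)\rightarrow\hocolim_\Pi Y[\sigma]\rightarrow Y,
\end{equation*}
where the first one retains the part of $\Gamma$ on which $t_0<t<t_r$.
This part is open and closed in $\Gamma$, and it is proper over $(q,x',y)$ because $t$ is bounded on it.
We check that the three maps are equivalences.

\emph{The first map.}
Translate the part $t>t_r$ of $\Gamma$ by $\tau$ in the coordinate $t$, and the part $t<t_0$ by $-\tau$.
Let both parts be empty for $\tau=\infty$.
This is a family over $Q\times[0,\infty]$, since on the translated parts a bound on $t$ gives a bound on $\tau$.
It is a deformation retraction of $Y(\sigma)$ onto $B(\sigma)$.

\emph{The second map.}
We fix $\sigma$ and we show that $Y(\sigma)\subset Y[\sigma]$ is an equivalence.
Choose a smooth map $v$ with $v(t_j)=p_j$ for all $j$.
The diffeomorphism $(x',t,y'')\mapsto(x'-v(t),t,y'')$ has unipotent derivative, and we frame it by the straight path.
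Composition with it is an automorphism of $Y$ which preserves $Y(\sigma)$.
This reduces us to the case where all $p_j$ are zero.
For $\Gamma\in Y[\sigma]$, the set $\Gamma\cap\{t=t_j\}$ is then proper over $(q,x',y)$, and its image misses $Q\times\{0\}$.
So it misses a uniform neighbourhood of $(x',y)=0$.
Shrinking the coordinates $x'$ and $y$ moves $\Gamma$ into $Y(\sigma)$, and Lemma~\ref{Families}(2) applies.

\emph{The third map.}
Each $Y[\sigma]$ is open in $Y$, by properness.
For a point $\Gamma\in Y$, the image of the $n$-manifold $\Gamma\cap\{y=0\}$ under $(x',t)$ has measure zero in $\RR^{n+k+1}$.
So there are points $(p,t)$ outside this image with $t$ arbitrarily large.
The coning argument above shows that $\{\sigma\mid\Gamma\in Y[\sigma]\}$ is weakly contractible, and Lemma~\ref{Families}(1) applies.

\emph{The diagonal case.}
For $T_k$ we use the subposet $\Pi_0\subset\Pi$ where all $p_j$ are zero.
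It is cofinal over $\Delta^{op}$ by the same argument.
The homotopies used for the first two maps are then diagonal.
If $\Gamma$ is diagonal, then the set of its points at which $y=0$ and $x'_1=\dots=x'_n=0$ is discrete, hence countable.
So only countably many pairs $(0,t)$ are excluded, and the third map is again an equivalence.
The zigzag for $T_k$ maps to the zigzag for $A_k$ by inclusion, compatibly with the projections to $\Delta^{op}$.
\end{proof}

\begin{lemm}\label{Top}
The inclusion $T_m(U)\subset A_m(U)$ is an equivalence.
\end{lemm}

\begin{proof}
Let $Y$ be either space.
The target is now $\RR^d$, with coordinate $x'$.
Let $Y_0\subset Y$ consist of the families with empty support,
and let $Y_1\subset Y$ consist of the families such that $0$ lies in the image of every $\varphi_q$.
These open subpresheaves cover $Y$, and $Y_0$ is contractible by Lemma~\ref{Shrinking}.

We have a map $Y_1\rightarrow U\times\RR^m$, which sends $\varphi$ to $\varphi^{-1}(0)$.
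We claim that it is an equivalence over every open set $O\subset U\times\RR^m$.
For a family in $Y_1$, the images of the $\varphi_q$ contain a uniform neighbourhood of $0$.
Shrinking $x'$ does not move $\varphi^{-1}(0)$, and it eventually makes every $\varphi_q$ surjective.
By Lemma~\ref{Families}(2), the preimage of $O$ is thus equivalent to the space of framed, respectively diagonal,
open embeddings $\RR^d\rightarrow U\times\RR^m$ with centre in $O$.
Such embeddings are determined up to homotopy by their $1$-jet and framing at the origin.
For a given centre, these data form a contractible space:
the space of paths in $GL_d$ starting at $1$, respectively the group of positive diagonal matrices.
The claim follows.

The intersection $Y_0\cap Y_1$ is the preimage of $U\times(\RR^m\setminus 0)$.
By Lemma~\ref{Families}(1), both $T_m(U)$ and $A_m(U)$ are identified with the homotopy pushout of
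\begin{equation*}
*\leftarrow U\times(\RR^m\setminus 0)\rightarrow U\times\RR^m,
\end{equation*}
compatibly with the inclusion.
\end{proof}

\begin{lemm}\label{Connected}
For $k\geq 1$, the spaces $T_k(U)$ and $A_k(U)$ are connected.
\end{lemm}

\begin{proof}
For a point $\Gamma$, the $C^1$ map $x':\Gamma\cap\{y=0\}\rightarrow\RR^{n+k}$ is not surjective, since its source has dimension $n$.
A translation of $x'$ therefore makes the support empty, and shrinking then makes $\Gamma$ empty.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Scanning}]
We show by descending induction that $T_k\rightarrow A_k$ is a homology equivalence for $1\leq k\leq m$.
The case $k=m$ is Lemma~\ref{Top}.
Let $1\leq k<m$, and assume the assertion for $k+1$.
The functor $\ZZ[-]$ commutes with bar constructions,
so $\Br\ZZ[T_k]\rightarrow\Br\ZZ[A_k]$ is an equivalence by Lemma~\ref{Delooping}.
The algebras $\ZZ[T_k]$ and $\ZZ[A_k]$ are connected by Lemma~\ref{Connected}, and Lemma~\ref{Nakayama} gives the assertion for $k$.

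By Lemmas~\ref{Bottom} and~\ref{Delooping}, the case $k=1$ says that $\Br T\rightarrow\Br A$ is a homology equivalence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} D. Ayala, J. Francis, \emph{Zero-pointed manifolds}, J. Inst. Math. Jussieu \textbf{20} (2021); arXiv:1409.2857.

\bibitem{BV} J. Boardman, R. Vogt, \emph{Homotopy invariant algebraic structures on topological spaces}, Lecture Notes in Math. \textbf{347}, Springer, 1973.

\bibitem{Fresse} B. Fresse, \emph{Props in model categories and homotopy invariance of structures}, Georgian Math. J. \textbf{17} (2010); arXiv:0812.2738.

\bibitem{GRW} S. Galatius, O. Randal-Williams, \emph{Monoids of moduli spaces of manifolds}, Geom. Topol. \textbf{14} (2010).

\bibitem{GGN} D. Gepner, M. Groth, T. Nikolaus, \emph{Universality of multiplicative infinite loop space machines}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem{GY} G. Ginot, S. Yalin, \emph{Deformation theory of bialgebras, higher Hochschild cohomology and formality}, arXiv:1606.01504.

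\bibitem{Habiro} K. Habiro, \emph{On the category of finitely generated free groups}, arXiv:1609.06599.

\bibitem{HLV} E. Hoffbeck, J. Leray, B. Vallette, \emph{Simplicial properadic homotopy}, arXiv:2505.22004.

\bibitem{HO} J. Hubbard, R. Oberste-Vorth, \emph{H\'enon mappings in the complex domain II}, in: Real and complex dynamical systems, Kluwer, 1995.

\bibitem{JFR} T. Johnson-Freyd, D. Reutter, \emph{How to build a Hopf algebra}, arXiv:2508.16787.

\bibitem{Kuperberg} G. Kuperberg, \emph{Noninvolutory Hopf algebras and $3$-manifold invariants}, Duke Math. J. \textbf{84} (1996).

\bibitem{LurieTFT} J. Lurie, \emph{On the classification of topological field theories}, arXiv:0905.0465.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, version of September 2017.

\bibitem{MacLane} S. Mac Lane, \emph{Categorical algebra}, Bull. Amer. Math. Soc. \textbf{71} (1965).

\bibitem{Markl} M. Markl, \emph{A resolution (minimal model) of the PROP for bialgebras}, J. Pure Appl. Algebra \textbf{205} (2006).

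\bibitem{May} J. P. May, \emph{The geometry of iterated loop spaces}, Lecture Notes in Math. \textbf{271}, Springer, 1972.

\bibitem{PRY} D. Petersen, V. Roca i Lucio, S. Yalin, \emph{Point-set models for homotopy coherent coalgebras}, arXiv:2601.03101.

\bibitem{Pirashvili} T. Pirashvili, \emph{On the PROP corresponding to bialgebras}, Cah. Topol. G\'eom. Diff\'er. Cat\'eg. \textbf{43} (2002), 221--239.

\bibitem{Segal} G. Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. \textbf{21} (1973).

\bibitem{Takeuchi} M. Takeuchi, \emph{Free Hopf algebras generated by coalgebras}, J. Math. Soc. Japan \textbf{23} (1971).

\bibitem{Yalin} S. Yalin, \emph{Simplicial localization of homotopy algebras over a prop}, arXiv:1307.4840.

\end{thebibliography}

\end{document}
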